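\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\itshape}{\par\medskip}
\begin{document}

\noindent UDC 515.122.4

\begin{center}
{\Large\bf Uniform continuity of the inverse in groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We prove that the left and right uniformities of a topological group coincide whenever every bounded left uniformly continuous real function on it is right uniformly continuous. This solves Itzkowitz's problem: proximal continuity of the inverse implies its uniform continuity. The solution follows from a description of the coarsest balanced refinement of an arbitrary group topology. We also show that ordinary continuity of the inverse is not a topological property of Baire paratopological groups or of pseudocompact semitopological groups.

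\smallskip
{\it Key words:} continuity of the inverse, balanced groups, functionally balanced groups, Itzkowitz's problem, paratopological groups, $\Delta$-Baire spaces.
\end{quote}

A group $G$ with a topology is {\it semitopological} if its multiplication is continuous in each variable, {\it paratopological} if multiplication is jointly continuous, and {\it topological} if the inverse $g\mapsto g^{-1}$ is continuous as well. A topological group carries the left uniformity, with entourages $\{(g,h):g^{-1}h\in U\}$, and the right uniformity, with entourages $\{(g,h):hg^{-1}\in U\}$, where $U$ runs over the neighborhoods of the identity $e$. The group is {\it balanced} (SIN) if these uniformities coincide. Equivalently, the inverse is uniformly continuous for the left uniformity, or $e$ has a base of conjugation-invariant neighborhoods. The group is {\it functionally balanced} (FSIN) if every bounded left uniformly continuous real function is right uniformly continuous. This means that the inverse is proximally continuous for the left uniformity.

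The search for topological conditions that make the inverse continuous goes back to Montgomery [1] and Ellis [2]. Reznichenko [3] proved that every regular $\Delta$-Baire paratopological group is topological. Here a space $X$ is {\it $\Delta$-Baire} if, whenever $P\subset X\times X$ contains the diagonal and has open vertical sections, $\overline P$ contains the square of a nonempty open set. Theorem 1 below shows that no topological condition can be both necessary and sufficient, even for Baire groups.

Our main subject is the uniform counterpart of this problem, known as Itzkowitz's problem (see [4] and the survey [5]): {\it is every functionally balanced group balanced?} Here too, positive answers have been obtained under conditions on the group. They cover locally compact groups [4, 6], almost metrizable groups [7], quasi-$k$-spaces [8], locally connected groups [9], locally precompact groups [10] and $\mathfrak c$-bounded $P$-groups [11]. To our knowledge, the general case has remained open. We prove in ZFC that the answer is positive for all topological groups (Theorem 3). This is a special case of Theorem 2, which applies to every group topology, functionally balanced or not.

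We begin with ordinary continuity.

\begin{stmt}{Theorem 1.}
Each of the following classes contains a Tychonoff group that has a discontinuous inverse and is homeomorphic to a topological group: {\rm (a)} Baire paratopological groups; {\rm (b)} pseudocompact semitopological groups.
\end{stmt}

{\bf Proof.} (a) We use a saturated version of the classical ring topology on $\mathbb Q$ given by the nonzero ideals of $\mathbb Z$. Take an elementary chain of rings $(R_\alpha)_{\alpha<\omega_1}$ in which $R_0=\mathbb Z$ and $R_{\alpha+1}$ is $|R_\alpha|^+$-saturated. Its union $R$ is an $\omega_1$-saturated integral domain elementarily equivalent to $\mathbb Z$. Choose a nonzero $n_\alpha\in R_{\alpha+1}$ divisible by all nonzero elements of $R_\alpha$. The ideals $H_\alpha=n_\alpha R$ decrease, and every nonzero ideal contains one of them. Their intersection is $\{0\}$, since $r\notin 2rR$ for $r\ne0$.

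Let $K$ be the field of fractions of $R$. The nonzero ideals $J$ of $R$ form a base at zero of a Hausdorff ring topology on $K$, because $JJ\subset J$ and $(a/b)\,bJ\subset J$. Thus $(K,+)$ is a topological group and the multiplicative group $G=K\setminus\{0\}$ is paratopological. For nonzero $n\in R$ we have $(1+3n)^{-1}\notin R$. As $R$ is a neighborhood of $1$, the inverse in $G$ is discontinuous. By saturation, every decreasing sequence of cosets of nonzero principal ideals has a common point. Hence $K$ and its open subspace $G$ are Baire.

Each coset of a nonzero principal ideal is open and homeomorphic to $R$. The space $K$ is the union of $|R|$ cosets of $R$, since distinct elements of the form $1/(r^2+2)$, $r\in R$, are incongruent modulo $R$. For $x\in G$ let $\alpha(x)$ be the least $\alpha$ with $x\notin H_\alpha$. This function is constant on $x+H_{\alpha(x)}$, so these cosets partition $G$. Each of them lies in one coset of $R$, so their number is again $|R|$. Therefore both $K$ and $G$ are topological sums of $|R|$ copies of $R$.

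(b) List, with repetitions, all $\mathbb Z_2$-valued functions on countable subsets of $\mathfrak c$ as $(\varphi_\alpha)_{\alpha<\mathfrak c}$, so that $\operatorname{dom}\varphi_\alpha\subset\alpha$. This is possible since $\operatorname{cf}\mathfrak c>\omega$. Let $E$ be the $\mathbb Z_2$-vector space with basis $(e_\alpha)_{\alpha<\mathfrak c}$. Define a symmetric bilinear form by $\langle e_\alpha,e_\beta\rangle=\langle e_\beta,e_\alpha\rangle=\varphi_\alpha(\beta)$ for $\beta\in\operatorname{dom}\varphi_\alpha$, and by zero on the other pairs of basis vectors. The map $x\mapsto(\langle x,e_\beta\rangle)_\beta$ is injective, and we give $E$ the topology induced by this map from $\mathbb Z_2^{\mathfrak c}$. The topological group $E\times E\times\mathbb Z_2$ projects onto every countable face of the Cantor cube containing it, so it is pseudocompact.

The form is separately continuous. For finite $J\subset\mathfrak c$, take $\varphi_\alpha$ equal to $0$ on $J$, and then $\varphi_\gamma$ equal to $0$ on $J$ and to $1$ at $\alpha$. Both $e_\alpha$ and $e_\gamma$ lie in the basic neighborhood of zero determined by $J$, and $\langle e_\alpha,e_\gamma\rangle=1$. So the form is discontinuous. The Heisenberg multiplication
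\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+\langle x,y'\rangle)
\]
makes the same space a semitopological group, and its inverse $(x,y,t)\mapsto(x,y,t+\langle x,y\rangle)$ is discontinuous. The theorem is proved.

\medskip
By Reznichenko's theorem, $(K,+)$ is a Baire topological group that is not $\Delta$-Baire. The usual source of nontopological pseudocompact groups cannot give (b): infinite pseudocompact Korovin orbits are not homeomorphic to topological groups [12].

From now on $(G,\tau)$ is a topological group. No separation axioms are needed. For a group topology $\sigma$ on $G$, a {\it $\sigma$-neighborhood} means a neighborhood of $e$ in $\sigma$. Let $L(\sigma)$ be the set of bounded left uniformly continuous functions, that is, of bounded $f:G\to\mathbb R$ such that $\sup_x|f(xu)-f(x)|\to0$ as $u\to e$ in $\sigma$. For $f\in L(\sigma)$ put
\[
N_f(v)=\sup_{x\in G}|f(vx)-f(x)|.
\]
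The function $f$ is right uniformly continuous exactly when $N_f$ is continuous at $e$.

\medskip
{\bf Definition.} For a group topology $\sigma$, let $\sigma^+$ be the group topology with subbase at $e$ consisting of the sets $\{v:N_f(v)<\varepsilon\}$, where $f\in L(\sigma)$ and $\varepsilon>0$. Let $\sigma^b$ be the group topology with base at $e$ consisting of the sets $\bigcap_{x\in G}xUx^{-1}$, where $U$ is a $\sigma$-neighborhood.

\medskip
The definition of $\sigma^+$ is correct. Indeed, $N_f(e)=0$, $N_f(v^{-1})=N_f(v)$ and $N_f(vw)\le N_f(v)+N_f(w)$. Moreover, $N_f(g^{-1}vg)=N_{f_g}(v)$, where $f_g(x)=f(g^{-1}x)$ and $f_g\in L(\sigma)$. The topology $\sigma^b$ is the coarsest balanced group topology containing $\sigma$.

Our aim is the equality $\tau^{++}=\tau^b$. Functions enter its proof only through the next proposition. Part (a) is the argument behind the Protasov--Saryev criterion for functional balance [13] (see also [5]).

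\begin{stmt}{Proposition 1.}
Let $\sigma$ be a group topology on $G$. Then {\rm (a)} for every $A\subset G$ and every $\sigma$-neighborhood $W$ there is a $\sigma^+$-neighborhood $V$ with $VA\subset AW$; {\rm (b)} $\sigma\subset\sigma^+\subset\sigma^b$.
\end{stmt}

{\bf Proof.} (a) We may assume $A\ne\emptyset$. Take a $\sigma$-continuous left-invariant pseudometric $d$ with $\{x:d(e,x)<1\}\subset W$ (see [14, Section 3.3]). The function $f(x)=\min\{1,d(x,A)\}$ belongs to $L(\sigma)$. If $N_f(v)<1$ and $a\in A$, then $f(va)<1$, so $va\in AW$.

(b) The first inclusion is (a) for $A=\{e\}$. For the second, suppose $|f(xu)-f(x)|\le\varepsilon$ for all $x\in G$ and $u\in U$. If $v\in\bigcap_x xUx^{-1}$, then $vx\in xU$ for all $x$, so $N_f(v)\le\varepsilon$. The proposition is proved.

\medskip
We have to pass from $VA\subset AU$ to the inclusions $Va\subset aU$ for all $a\in A$. The obstacle is that a small left translation may approximately permute the points of $A$. We remove it in two ways. If some sets $Ug$ are large in the left uniformity, there is room to attach well-founded trees of different ranks to the points of $A$, and a translation that approximately preserves the forest cannot permute its roots. If the sets $Ug$ are small, then $A$ lies in a product of two sets so sparse that small translations cannot permute their points.

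In Propositions 2 and 3, $U$ is a fixed symmetric $\tau$-neighborhood. A set is {\it $U^k$-separated} if $y\notin xU^k$ for any two distinct points $x,y$ of it. For $M\subset G$ let
\[
\theta(M)=\min\{|F|:F\subset G,\ M\subset FU^4\}.
\]
Note that $\theta(xM)=\theta(M)$ for $x\in G$.

\begin{stmt}{Proposition 2.}
Let $A$ be an infinite $U^4$-separated set and let $\Gamma\subset G$. Suppose that for every cardinal $\nu<|A|$ there is $g\in\Gamma$ such that $\theta(Ug)$ is infinite and greater than $\nu$. Let $\sigma$ be a group topology on $G$, and let $W\subset U$ be a symmetric $\sigma$-neighborhood with $Wg\subset gU$ for all $g\in\Gamma$. Then there is a $\sigma^+$-neighborhood $V$ such that $Va\subset aU$ for all $a\in A$.
\end{stmt}

{\bf Proof.} Let $\kappa=|A|$ and enumerate $A=\{a_\alpha:\alpha<\kappa\}$ without repetitions. For each cardinal $\nu<\kappa$ choose $g_\nu\in\Gamma$ as in the hypothesis, using one and the same element for all finite $\nu$.

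{\bf The forest.} For $\alpha<\kappa$ let $T_\alpha$ consist of all finite sequences
\[
p=\bigl(\alpha,(\beta_1,\xi_1),\dots,(\beta_n,\xi_n)\bigr),
\qquad n\ge0,\quad \alpha>\beta_1>\dots>\beta_n,\quad \xi_1,\dots,\xi_n<\alpha,
\]
where the $\beta_i$ and $\xi_i$ are ordinals. We call these sequences {\it nodes}, and those with $n=0$ {\it roots}. The {\it rank} $r(p)$ is $\beta_n$ if $n>0$, and $\alpha$ if $n=0$. Let $C(p)$ be the set of {\it children} of $p$, that is, of nodes extending $p$ by one term. The ranks of the children of $p$ are exactly the ordinals below $r(p)$.

For $p\in T_\alpha$ put $g(p)=g_{|\alpha|}$. We have $|C(p)|=|r(p)\times\alpha|$. If $r(p)>0$, this cardinal is finite for finite $\alpha$ and equals $|\alpha|$ for infinite $\alpha$. Hence
\begin{equation}
g(p)=g_{|C(p)|}\quad\text{whenever }C(p)\ne\emptyset.
\end{equation}

{\bf Placing the forest in $G$.} We assign a point $x_p\in G$ to each node. For roots put $x_{(\alpha)}=a_\alpha$. Well-order the other nodes first by $\alpha$, then by length, and then arbitrarily, and proceed by recursion. Let $q\in C(p)$, where $p\in T_\alpha$. The point $x_p$ is already defined. All nodes preceding $q$ belong to $\bigcup_{\gamma\le\alpha}T_\gamma$, which is finite for finite $\alpha$ and has cardinality $|\alpha|$ otherwise. So their number is less than $\theta(Ug(p))=\theta(x_pUg(p))$. We can therefore choose
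\[
x_q\in x_pUg(p)
\]
outside the sets $x_{q'}U^4$ for all preceding nonroot nodes $q'$. Put $s_q=x_qg(p)^{-1}$. Then
\begin{equation}
s_q\in x_pU\quad\text{and}\quad x_q=s_qg(p)\qquad\text{for }q\in C(p).
\end{equation}
Call two nodes {\it similar} if both are roots or neither is a root. By the construction and the assumption on $A$,
\begin{equation}
\text{if $p$ and $p'$ are similar and }x_{p'}\in x_pU^4,\text{ then }p=p'.
\end{equation}

Let $S_0$ be the set of the points $s_q$ for which the parent of $q$ is a root. Let $S_1$ be the set of the points $s_q$ for which the parent of $q$ is not a root. By Proposition 1(a) there is a symmetric $\sigma^+$-neighborhood $V$ such that
\begin{equation}
VA\subset AW,\qquad VS_0\subset S_0W,\qquad VS_1\subset S_1W.
\end{equation}
Write $p\sim p'$ if $p$ and $p'$ are similar and $vx_p\in x_{p'}U$ for some $v\in V$. This relation is symmetric, because $U$ and $V$ are symmetric.

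{\bf Passing to children.} We show that if $p\sim p'$, then for every $q\in C(p)$ there is $q'\in C(p')$ with $q\sim q'$. Fix $v\in V$ with $vx_p\in x_{p'}U$. By (4), for each $q\in C(p)$ we can choose a node $q'$ such that $vs_q\in s_{q'}W$ and the parent $p''$ of $q'$ is similar to $p$. By (2),
\[
x_{p''}\in s_{q'}U\subset vs_qWU\subset vx_pUWU\subset x_{p'}U^4.
\]
So $p''=p'$ by (3), and $q\mapsto q'$ maps $C(p)$ into $C(p')$.

This map is injective. Indeed, if $q_1$ and $q_2$ have the same image, then $s_{q_2}\in s_{q_1}W^2$. Hence
\[
x_{q_2}=s_{q_2}g(p)\in s_{q_1}W^2g(p)\subset s_{q_1}g(p)U^2=x_{q_1}U^2,
\]
and $q_1=q_2$ by (3). Thus $|C(p)|\le|C(p')|$. Since also $p'\sim p$, the two cardinals are equal. If $C(p)\ne\emptyset$, then (1) gives $g(p)=g(p')$, and for $q\in C(p)$ we obtain
\[
vx_q=vs_qg(p)\in s_{q'}Wg(p')\subset s_{q'}g(p')U=x_{q'}U.
\]
Neither $q$ nor $q'$ is a root, so $q\sim q'$.

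{\bf Preservation of rank.} We prove by induction on $r(p')$ that $p\sim p'$ implies $r(p)\le r(p')$. If $r(p)>r(p')$, take $q\in C(p)$ with $r(q)=r(p')$, and then $q'\in C(p')$ with $q\sim q'$. Since $r(q')<r(p')$, the induction hypothesis gives $r(q)\le r(q')<r(p')$, a contradiction. By symmetry, $p\sim p'$ implies $r(p)=r(p')$.

Now let $v\in V$ and $\alpha<\kappa$. By (4), $va_\alpha\in a_\beta W\subset a_\beta U$ for some $\beta$. Then $(\alpha)\sim(\beta)$, and comparing ranks gives $\alpha=\beta$. Thus $Va_\alpha\subset a_\alpha U$. The proposition is proved.

\medskip
The next proof uses a known observation (see [5, 10]): for a set that is uniformly discrete in the lower (Roelcke) uniformity, the inclusion $VA\subset AW$ with small $V$ and $W$ holds point by point. We apply it to the two factors of a product.

\begin{stmt}{Proposition 3.}
Let $A$ be an infinite $U^{18}$-separated set and let $\kappa=|A|$. Suppose that for every $\Gamma\subset G$ with $|\Gamma|<\kappa$ the set $U\Gamma$ is covered by fewer than $\kappa$ left translates of $U^8$. Then there is a $\tau^{++}$-neighborhood $V$ such that $Va\subset aU$ for all $a\in A$.
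\end{stmt}

{\bf Proof.} A left translate of $U^9$ contains at most one point of $A$. So $G$ is not covered by fewer than $\kappa$ such translates. Let $A=\{a_\alpha:\alpha<\kappa\}$. By recursion on $\alpha$ choose
\[
t_\alpha\notin U\{t_\beta:\beta<\alpha\}U\ \cup\ a_\alpha U\{s_\beta^{-1}:\beta<\alpha\}U
\]
and put $s_\alpha=t_\alpha^{-1}a_\alpha$. The choice is possible because, by the hypothesis, each of the two excluded sets is covered by fewer than $\kappa$ left translates of $U^9$. If $s_\alpha\in Us_\beta U$ with $\beta<\alpha$, then $t_\alpha=a_\alpha s_\alpha^{-1}\in a_\alpha Us_\beta^{-1}U$, which was excluded. The relation $y\in UxU$ is symmetric, so
\begin{equation}
t_\beta\notin Ut_\alpha U\quad\text{and}\quad s_\beta\notin Us_\alpha U\qquad\text{for all }\alpha\ne\beta.
\end{equation}

Put $S=\{s_\alpha:\alpha<\kappa\}$ and $T=\{t_\alpha:\alpha<\kappa\}$. Proposition 1 gives a symmetric $\tau^+$-neighborhood $W\subset U$ with $WS\subset SU$, and then a $\tau^{++}$-neighborhood $V\subset U$ with $VT\subset TW$. If $w\in W$ and $ws_\alpha\in s_\beta U$, then $s_\beta\in Us_\alpha U$, so $\beta=\alpha$ by (5). Hence $Ws_\alpha\subset s_\alpha U$. In the same way $Vt_\alpha\subset t_\alpha W$. Therefore
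\[
Va_\alpha=Vt_\alpha s_\alpha\subset t_\alpha Ws_\alpha\subset t_\alpha s_\alpha U=a_\alpha U.
\]
The proposition is proved.

\begin{stmt}{Theorem 2.}
For every topological group $(G,\tau)$ we have $\tau^{++}=\tau^b$.
\end{stmt}

{\bf Proof.} By Proposition 1(b), $\tau\subset\tau^+\subset\tau^{++}\subset(\tau^+)^b\subset(\tau^b)^b=\tau^b$.

For the reverse inclusion, let $O$ be a $\tau$-neighborhood. Choose a symmetric $\tau$-neighborhood $U$ with $U^{37}\subset O$ and a maximal $U^{18}$-separated set $A\subset G$. Then $G=AU^{18}$. It suffices to find a $\tau^{++}$-neighborhood $V$ such that
\begin{equation}
Va\subset aU\quad\text{for all }a\in A.
\end{equation}
Indeed, for $x=au$ with $a\in A$ and $u\in U^{18}$, this gives $x^{-1}Vx\subset u^{-1}Uu\subset O$. Hence $V\subset\bigcap_x xOx^{-1}$.

If $A$ is finite, take $V=\bigcap_{a\in A}aUa^{-1}$. Let $\kappa=|A|$ be infinite. If the hypothesis of Proposition 3 holds, that proposition gives (6). Otherwise there is $\Gamma_0\subset G$ with $|\Gamma_0|<\kappa$ such that $U\Gamma_0$ is not covered by fewer than $\kappa$ left translates of $U^8$. Let $\Gamma$ be a maximal $U^4$-separated subset of $\Gamma_0$. Since $\Gamma_0\subset\Gamma U^4$, an inclusion $U\Gamma\subset FU^4$ implies $U\Gamma_0\subset FU^8$. Consequently,
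\begin{equation}
\sum_{g\in\Gamma}\theta(Ug)\ge\theta(U\Gamma)\ge\kappa.
\end{equation}

Suppose $\Gamma$ is finite. Then $\theta(Ug)\ge\kappa$ for some $g\in\Gamma$. Apply Proposition 2 to the sets $A$ and $\{g\}$, with $\sigma=\tau$ and $W=U\cap gUg^{-1}$. It gives a $\tau^+$-neighborhood $V$ satisfying (6).

Suppose $\Gamma$ is infinite. For every cardinal $\nu<\kappa$ there is $g\in\Gamma$ with $\theta(Ug)>\max\{\nu,|\Gamma|\}$, since otherwise the sum in (7) would be at most $\max\{\nu,|\Gamma|\}<\kappa$. In particular, $\theta(Uh)>|\Gamma|$ for some $h\in\Gamma$. We use Proposition 2 twice. First apply it with $\Gamma$ in place of $A$ and $\{h\}$ in place of $\Gamma$, for the topology $\tau$ and the neighborhood $U\cap hUh^{-1}$. This gives a $\tau^+$-neighborhood $W$ such that $Wg\subset gU$ for all $g\in\Gamma$. Shrinking $W$, we may assume that it is symmetric and contained in $U$. Now apply Proposition 2 to $A$, $\Gamma$, $\sigma=\tau^+$ and $W$. It gives a $\tau^{++}$-neighborhood $V$ satisfying (6). The theorem is proved.

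\medskip
The number of steps in Theorem 2 cannot be reduced.

\begin{stmt}{Proposition 4.}
There is a metrizable group $(G,\tau)$ with $\tau^+\ne\tau^b$.
\end{stmt}

{\bf Proof.} Choose integers $k_l\ge2$ recursively so that $k_l>l^{m_l}$, where $b_l=\prod_{i<l}k_i$ and $m_l=b_l^{b_l}$. Let $X=\bigoplus_{l<\omega}\mathbb Z_{k_l}$ and $B_l=\bigoplus_{i<l}\mathbb Z_{k_i}$. Let $G$ consist of the permutations of $X$ that, for every $l$, map cosets of $B_l$ onto cosets of $B_l$. The pointwise stabilizers of the finite sets $B_l$ form a base at $e$ of a metrizable group topology $\tau$. Since $G$ contains the translations of $X$, it acts transitively, and so $\tau^b$ is discrete.

Let $f_1,\dots,f_j\in L(\tau)$ and $\varepsilon>0$. For some $n$ there is a coloring $c$ of the restrictions $g|B_n$, $g\in G$, with finitely many colors, such that $c(g|B_n)=c(h|B_n)$ implies $|f_i(g)-f_i(h)|\le\varepsilon$ for all $i$. Take $l$ greater than both $n$ and the number of colors. Let $\Phi$ be the set of those restrictions $g|B_n$ whose range lies in $B_l$. Then $|\Phi|\le m_l$. Each $z$ in the summand $\mathbb Z_{k_l}$ determines a coloring $\varphi\mapsto c(z+\varphi)$ of $\Phi$. As $k_l>l^{m_l}$, two distinct elements $z,z'$ determine the same coloring.

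Let $v$ interchange $z+x$ and $z'+x$ for all $x\in B_l$ and fix the other points. Then $v\in G\setminus\{e\}$. Each set $gB_n$ lies in a single coset of $B_l$, so $c(vg|B_n)=c(g|B_n)$ for all $g\in G$. Hence $N_{f_i}(v)\le\varepsilon$ for all $i$, and $\tau^+$ is not discrete. The proposition is proved.

\medskip
Theorem 2 yields the solution of Itzkowitz's problem, which we state together with its usual reformulations.

\begin{stmt}{Theorem 3.}
For a topological group $G$ the following conditions are equivalent:

{\rm (a)} $G$ is balanced, that is, the inverse is uniformly continuous for the left uniformity;

{\rm (b)} every left uniformly continuous real function on $G$ is right uniformly continuous;

{\rm (c)} $G$ is functionally balanced;

{\rm (d)} for every $A\subset G$ and every neighborhood $U$ of $e$ there is a neighborhood $V$ of $e$ with $VA\subset AU$;

{\rm (e)} the inverse extends to a continuous self-map of the Samuel compactification of the left uniformity of $G$.
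\end{stmt}

{\bf Proof.} Let $\tau$ be the topology of $G$. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) and (a)$\Rightarrow$(d) are immediate.

If (c) holds, then $N_f$ is continuous at $e$ for every $f\in L(\tau)$. Together with Proposition 1(b), this gives $\tau^+=\tau$. By Theorem 2, $\tau^b=\tau^{++}=\tau$, which is (a).

The implication (d)$\Rightarrow$(c) is known [13], and we recall the argument. Let $f\in L(\tau)$ and $\varepsilon>0$, and choose $U$ with $|f(xu)-f(x)|\le\varepsilon$ for all $x\in G$ and $u\in U$. There are only finitely many distinct sets $A_k=\{x:f(x)\le k\varepsilon\}$, $k\in\mathbb Z$. Take a symmetric neighborhood $V$ with $VA_k\subset A_kU$ for all $k$. Then $f(vx)\le f(x)+2\varepsilon$ for $v\in V$ and $x\in G$. By symmetry, $N_f\le2\varepsilon$ on $V$.

Finally, the real functions that extend continuously to the Samuel compactification are exactly the members of $L(\tau)$. So (e) holds if and only if $x\mapsto f(x^{-1})$ belongs to $L(\tau)$ for every $f\in L(\tau)$, and this is (c). The theorem is proved.

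\begin{center}{\bf References}\end{center}
{\small
\begin{enumerate}\setlength{\itemsep}{0pt}
\item {\it Montgomery D.} Continuity in topological groups // Bull. Amer. Math. Soc. 1936. {\bf 42.} 879--882.
\item {\it Ellis R.} A note on the continuity of the inverse // Proc. Amer. Math. Soc. 1957. {\bf 8.} 372--373.
\item {\it Reznichenko E.A.} Continuity of the inverse in groups (in Russian) // arXiv:2106.01803. 2021.
\item {\it Itzkowitz G.L.} Uniformities and uniform continuity on topological groups // General Topology and Applications. Lecture Notes in Pure and Appl. Math. {\bf 134.} N.Y.: Dekker, 1991. 155--178.
\item {\it Bouziad A., Troallic J.-P.} Problems about the uniform structures of topological groups // Open Problems in Topology II. Amsterdam: Elsevier, 2007. 359--366.
\item {\it Milnes P.} Uniformity and uniformly continuous functions for locally compact groups // Proc. Amer. Math. Soc. 1990. {\bf 109.} 567--570.
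\item {\it Protasov I.V.} Functionally balanced groups // Math. Notes. 1991. {\bf 49.} 614--616.
\item {\it Troallic J.-P.} Sequential criteria for equicontinuity and uniformities on topological groups // Topol. Appl. 1996. {\bf 68.} 83--95.
\item {\it Megrelishvili M., Nickolas P., Pestov V.} Uniformities and uniformly continuous functions on locally connected groups // Bull. Austral. Math. Soc. 1997. {\bf 56.} 279--283.
\item {\it Bouziad A., Troallic J.-P.} Left and right uniform structures on functionally balanced groups // Topol. Appl. 2006. {\bf 153.} 2351--2361.
\item {\it Shlossberg M.} Balanced and functionally balanced $P$-groups // Topol. Algebra Appl. 2018. {\bf 6.} 53--59.
\item {\it Reznichenko E., Tkachenko M.} All countable subsets of pseudocompact quasitopological Korovin groups are closed, discrete and $C^*$-embedded // arXiv:2302.11251. 2023.
\item {\it Protasov I.V., Saryev A.} The semigroup of closed subsets of a topological group (in Russian) // Izv. Akad. Nauk Turkmen. SSR. Ser. Fiz.-Tekhn. Khim. Geol. Nauk. 1988. N3. 21--25.
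\item {\it Arhangel'skii A.V., Tkachenko M.G.} Topological Groups and Related Structures. Paris: Atlantis Press, 2008.
\end{enumerate}
}

\end{document}
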